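\documentclass[a4paper]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\scal}[2]{\langle #1, #2 \rangle}
\newcommand{\setsuch}[2]{\left\{ #1 \; \middle| \; #2 \right\}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
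\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Unit}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{Compact quotients of pseudo-Riemannian hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\HH^{p,q} = \OO(p,q+1)/\OO(p,q)$, with $q \geq 1$ and $p \geq (q+1)(3q+8)$. We determine all discrete groups acting properly and cocompactly on~$\HH^{p,q}$: they exist only for $q = 1$ and $q = 3$, and they are complex or quaternionic hyperbolic lattices. Thus $\HH^{4n,2}$ has no compact quotient for $n \geq 11$. Together with a theorem of Kassel, Morita and Tholozan, this proves Kobayashi's space form conjecture for all but finitely many signatures~$(p,q)$.
\end{abstract}

\section{Introduction}
\label{sec:1}

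\subsection{Rigidity of cocompact actions}
\label{sec:1.1}

Let $p, q \geq 1$, let $b$ be the standard symmetric bilinear form of signature $(p,q+1)$ on~$\R^{p,q+1}$, and let $G := \OO(p,q+1)$. The quadric
\[\HH^{p,q} := \setsuch{v \in \R^{p,q+1}}{b(v,v) = -1} \simeq G/\OO(p,q)\]
is the model space of signature $(p,q)$ and constant curvature~$-1$. It \emph{has a compact quotient} if some discrete subgroup~$\Gamma$ of~$G$ acts on it properly and cocompactly.

Two infinite families of compact quotients were found by Kulkarni~\cite{Ku}. The groups
\[\Unit(d,1) \rtimes \Z/2\Z \subset \OO(2d,2) \quad\text{and}\quad \Sp(d,1) \cdot \Sp(1) \subset \OO(4d,4)\]
act transitively, with compact stabilizers, on $\HH^{2d,1}$ and on~$\HH^{4d,3}$, so that any of their cocompact lattices can serve as~$\Gamma$. Our main result says that, when $p$ is large compared with~$q$, there is nothing else.

\begin{theorem*}
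Let $q \geq 1$ and $p \geq (q+1)(3q+8)$. Let $\Gamma$ be a discrete subgroup of $\OO(p,q+1)$ acting properly and cocompactly on~$\HH^{p,q}$. Then one of the following holds:
\begin{enumerate}[label=\alph*)]
\item $q = 1$, $p = 2d$, and $\Gamma$ is conjugate to a cocompact lattice of $\Unit(d,1) \rtimes \Z/2\Z$;
\item $q = 3$, $p = 4d$, and $\Gamma$ is conjugate to a cocompact lattice of $\Sp(d,1) \cdot \Sp(1)$.
\end{enumerate}
\end{theorem*}

\begin{example*}~
\begin{itemize}
\item $\HH^{p,2}$ has no compact quotient for $p \geq 42$, and $\HH^{p,7}$ has none for $p \geq 232$.
\item For $d \geq 17$, every compact quotient of $\HH^{4d,3}$ comes from a lattice of $\Sp(d,1) \cdot \Sp(1)$.
\end{itemize}
\end{example*}

Some lower bound on~$p$ is necessary. Indeed $\Spin(8,1)$ acts properly and transitively on~$\HH^{8,7}$ (see \cite{K-Y}), and there are compact quotients of $\HH^{2,1}$ (\cite{Go}) and of~$\HH^{4,3}$ (\cite{K-K}) which do not come from the above lattices. For $q = 1$, the conclusion of the theorem was conjectured by Zeghib~\cite{Ze}. Our main interest is in the case $q \geq 2$.

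\subsection{The space form problem}
\label{sec:1.2}

Kobayashi's \emph{space form conjecture} (\cite{Ko}, \cite{K-Y}) states that, for $p, q \geq 1$, the space $\HH^{p,q}$ has a compact quotient only if
\begin{equation}
\label{eq:list}
(p,q) = (2d,1), \quad (4d,3) \quad\text{or}\quad (8,7).
\end{equation}

Compact quotients were ruled out for $p \leq q$ by Calabi--Markus and Wolf (\cite{C-M}, \cite{Wo}), for $pq$ odd by Kulkarni~\cite{Ku}, for $p = q+1$ odd by Benoist~\cite{Be}, and for all odd~$p$ by Tholozan and Morita (\cite{Th}, \cite{Mo}). All these results are contained in a recent theorem of Kassel, Morita and Tholozan (\cite{K-M-T}~Th.~1.7): \emph{if $\HH^{p,q}$ has a compact quotient, then $2^{\nu(q)}$ divides~$p$}, where
\[\nu(q) := \begin{cases}
\lfloor q/2 \rfloor & \text{if } q \equiv 0, 6, 7 \pmod 8, \\
\lfloor q/2 \rfloor + 1 & \text{otherwise.}
\end{cases}\]
This is the Hurwitz--Radon condition. For each $q \neq 1, 3$, it leaves infinitely many values of~$p$ undecided. Since $2^{\nu(q)}$ grows exponentially and our bound is quadratic, the two theorems together leave only finitely many pairs~$(p,q)$.

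\begin{corollary}
\label{cor:1}
The space form conjecture holds for all signatures $(p,q)$, with at most $155$ exceptions. It holds whenever $q \geq 20$, and whenever $p > 1024$.

In particular, for $q \geq 20$ and any $p \geq 1$, the space $\HH^{p,q}$ has no compact quotient.
\end{corollary}

The $155$ remaining signatures are listed in~\ref{sec:6.3}. They are not settled in this paper.

In terms of manifolds, the theorem reads as follows.

\begin{corollary}
\label{cor:2}
Let $q \geq 2$ and $p \geq (q+1)(3q+8)$. Let $N$ be a compact connected complete pseudo-Riemannian manifold of signature $(p,q)$ and constant curvature~$-1$. Then $q = 3$, and a finite cover of~$N$ is a bundle of $3$-spheres over a compact quaternionic hyperbolic manifold.
\end{corollary}

A competing conjecture (\cite{K-M-T}~Conj.~1.14, going back to Kobayashi and Yoshino) predicts that the Hurwitz--Radon condition is also sufficient for the existence of a compact quotient. By the theorem, this prediction fails for every $q \neq 1, 3$ and all large multiples~$p$ of~$2^{\nu(q)}$.

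~

The proof of the theorem has four steps. In their description, $(p,q)$ and $\Gamma$ satisfy the assumptions of the theorem and $k := q+1$.

\subsection{The barycentric vector field {\normalsize \itshape (see Chapter~\ref{sec:3})}}
\label{sec:1.3}

Borrowing a word from finite geometry, we call \emph{spread} a compact set of maximal isotropic subspaces of~$\R^{p,k}$ such that every isotropic line lies in exactly one of them. It follows from the work of Kassel--Tholozan~\cite{K-T} and of Gu\'eritaud--Guichard--Kassel--Wienhard~\cite{G-G-K-W} that $\Gamma$ preserves a spread~$\Lambda$, namely its limit set. A priori $\Lambda$ may be a fractal.

Let $X$ be the Riemannian symmetric space of~$G$. A point $z$ of~$X$ determines a round probability measure on the space of isotropic lines, hence a probability measure on~$\Lambda$. Each element of~$\Lambda$ determines a tangent vector at~$z$, pointing towards it. The average of these vectors is a smooth $\Gamma$-invariant vector field~$V$ on~$X$. For a subspace $T$ of a tangent space of~$X$, let $\dive_T V$ be the trace of $\nabla V$ on~$T$.

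\begin{proposition*}
The supremum of $\dive_T V$, over all tangent $p$-planes~$T$, is nonnegative.
\end{proposition*}

Otherwise the flow of~$V$ would shrink every $p$-cycle of $\Gamma \backslash X$, whereas an invariant $p$-form introduced by Tholozan~\cite{Th} has a nonzero period.

This way of arguing comes from the barycenter method of Douady--Earle~\cite{D-E} and Besson--Courtois--Gallot~\cite{B-C-G}, from its use by Kapovich~\cite{Ka} to bound homological dimension, and most directly from the natural flow of Connell--McReynolds--Wang~\cite{C-M-W}. The natural flow is a gradient flow built from Patterson--Sullivan measures. Our field is built instead from the Lebesgue measure on the space of isotropic lines, whose moments can be computed exactly.

\subsection{Contraction of $p$-volumes {\normalsize \itshape (see Chapter~\ref{sec:4})}}
\label{sec:1.4}

The main step is an inequality in the opposite direction. It does not involve~$\Gamma$.

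\begin{proposition*}
For every spread and every tangent $p$-plane~$T$, we have $\dive_T V \leq 0$.
\end{proposition*}

Maximal isotropic subspaces are the graphs of linear isometries $\R^k \to \R^p$. We say that a spread is a \emph{Hurwitz spread} if it is a sphere in a $p$-dimensional vector subspace of $\Hom(\R^k, \R^p)$. The precise form of the inequality says that $-\dive_T V$ controls the $L^2$-distance between the spread, seen from the base point of~$T$, and a linear model attached to~$T$.

\subsection{Linearity of the limit set {\normalsize \itshape (see Chapter~\ref{sec:5})}}
\label{sec:1.5}

The first two steps show that translates of~$\Lambda$ converge in measure to a Hurwitz spread. Since $\Gamma$ acts cocompactly on the distinct triples of~$\Lambda$, we can keep the translating elements bounded.

\begin{proposition*}
There exists $g$ in~$G$ such that $g^{-1}\Lambda$ is a Hurwitz spread.
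\end{proposition*}

\subsection{Symmetries of Hurwitz spreads {\normalsize \itshape (see Chapter~\ref{sec:6})}}
\label{sec:1.6}

Hurwitz spreads exist exactly when the Hurwitz--Radon condition holds, but most of them have few symmetries.

\begin{proposition*}
If the stabilizer in~$G$ of a Hurwitz spread is not compact, then it is conjugate to $\Unit(d,1) \rtimes \Z/2\Z$ or to $\Sp(d,1) \cdot \Sp(1)$.
\end{proposition*}

From one noncompact infinitesimal symmetry we construct an associative division algebra of dimension~$k$. The values $q = 1$ and $q = 3$ then come from the theorem of Frobenius.

\section{Preliminaries}
\label{sec:2}

\subsection{The symmetric space}
\label{sec:2.1}

From now on $k := q+1 \geq 2$, $p > k$ and $n := p+k-2$. We write $\scal{\cdot}{\cdot}$ and $|\cdot|$ for the Euclidean inner products and norms on $\R^p$ and~$\R^k$. We use the same symbols for the Hilbert--Schmidt inner product $\scal{Y}{Z} = \tr(Y^\tp Z)$ and norm of linear maps between Euclidean spaces. We have $\R^{p,k} = \R^p \oplus \R^k$ and
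\[b((w,u),(w',u')) = \scal{w}{w'} - \scal{u}{u'}.\]

Let $K := \OO(p) \times \OO(k)$ and $M := \Hom(\R^k, \R^p)$. The Lie algebra of~$G$ consists of the matrices
\begin{equation}
\label{eq:lie}
\zeta = \begin{pmatrix} \alpha & Y \\ Y^\tp & \alpha' \end{pmatrix}
\end{equation}
with $Y$ in~$M$ and $\alpha$, $\alpha'$ antisymmetric. When $\alpha$ and $\alpha'$ vanish, we denote this matrix by~$\widehat{Y}$.

The symmetric space $X = G/K$ is the set of negative definite $k$-planes of~$\R^{p,k}$, with base point $o := \R^k$. We identify $T_o X$ with~$M$ by means of $Y \mapsto \widehat{Y}$, and we give $X$ the invariant metric that extends the inner product of~$M$. An element $(\kappa, \kappa')$ of~$K$ acts on~$M$ by $Y \mapsto \kappa Y \kappa'^{-1}$. Parallel transport along the geodesic $t \mapsto \exp(t\widehat{Y}) o$ is given by the differential of~$\exp(t\widehat{Y})$.

\subsection{Isotropic lines and isotropic subspaces}
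\label{sec:2.2}

We identify the set of isotropic half-lines with
\[\Sigma := \setsuch{(w,u) \in \R^p \times \R^k}{|w| = |u| = 1},\]
and we let $\sigma$ be the product of the round probability measures. In polar coordinates, the $G$-invariant measure on the isotropic cone is $s^{n-1}\, ds\, d\sigma$. Hence, for $g$ in~$G$ and $v$ in~$\Sigma$, if the vector $gv$ equals $\rho v'$ with $\rho > 0$ and $v'$ in~$\Sigma$, then the Jacobian at~$v$ of the action of~$g$ on~$\Sigma$ is
\begin{equation}
\label{eq:jac}
J_g(v) = \rho^{-n}.
\end{equation}

A maximal isotropic subspace is the graph $\setsuch{(\varphi u, u)}{u \in \R^k}$ of a unique element of
\[S := \setsuch{\varphi \in M}{\varphi^\tp \varphi = I}.\]
We identify $\varphi$ with its graph. Note that $|\varphi|^2 = k$. The group $G$ thus acts on~$S$, and for $\zeta$ as in~\eqref{eq:lie} we have
\begin{equation}
\label{eq:inf}
\frac{d}{dt}\Big|_{t=0} \exp(t\zeta) \cdot \varphi = \alpha\varphi - \varphi\alpha' + Y - \varphi Y^\tp \varphi.
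\end{equation}

Two elements $\varphi$, $\varphi'$ of~$S$ are \emph{transverse} if $b$ pairs their graphs nondegenerately, that is, if $I - \varphi^\tp \varphi'$ is invertible. This holds if and only if the graphs intersect trivially, because the symmetric part of $I - \varphi^\tp \varphi'$ is $\frac{1}{2}(\varphi - \varphi')^\tp(\varphi - \varphi')$.

\subsection{Spreads}
\label{sec:2.3}

\begin{definition*}
A \emph{spread} is a compact subset $\Lambda$ of~$S$ such that, for every $(w,u)$ in~$\Sigma$, exactly one element $\varphi$ of~$\Lambda$ satisfies $\varphi u = w$. We denote this element by $\varphi_\Lambda(w,u)$.
\end{definition*}

The map $\varphi_\Lambda : \Sigma \to S$ has image~$\Lambda$. It is continuous since its graph is closed. Distinct elements of~$\Lambda$ are transverse. For $g$ in~$G$, the set $g\Lambda$ is a spread and
\begin{equation}
\label{eq:equiv}
\varphi_{g\Lambda}(g \cdot v) = g \cdot \varphi_\Lambda(v) \quad\text{for all } v \in \Sigma.
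\end{equation}

\begin{definition*}
A \emph{Hurwitz space} is a $p$-dimensional vector subspace $T$ of~$M$ such that $Z^\tp Z$ is a scalar matrix for every $Z$ in~$T$. We then set $\Lambda_T := T \cap S$.
\end{definition*}

If $T$ is a Hurwitz space and $u$ a unit vector, the map $Z \mapsto \sqrt{k}\, Zu$ is a linear isometry from $T$ onto~$\R^p$. It follows that $\Lambda_T$ is a spread. These are the Hurwitz spreads.

\subsection{The limit set of~$\Gamma$}
\label{sec:2.4}

Let $\Gamma$ be a discrete subgroup of~$G$ acting properly and cocompactly on~$\HH^{p,q}$. We use the following two results, valid for $p > k \geq 2$.

\begin{enumerate}[label=\roman*)]
\item (\cite{K-T} Th.~1.11, Table~1\,(i) and Rem.~1.10) The group $\Gamma$ is word hyperbolic, and its inclusion in~$G$ is Anosov with respect to the stabilizer of a maximal isotropic subspace. In particular (\cite{G-W}), it has a continuous equivariant boundary map $\xi : \partial\Gamma \to S$, which sends distinct points to transverse subspaces.
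\item (\cite{G-W}, \cite{G-G-K-W}) Compactify $\HH^{p,q}$ by adding the space of isotropic lines. Such an Anosov subgroup acts properly on the complement, in this compactification, of the set of lines contained in some~$\xi(x)$.
\end{enumerate}

The next lemma is a direct consequence. It contains all that we need from the theory of Anosov subgroups.

\begin{lemma*}
The set $\Lambda := \xi(\partial\Gamma)$ is a $\Gamma$-invariant spread, and $\Gamma$ acts cocompactly on the set $\Lambda^{(3)}$ of triples of distinct elements of~$\Lambda$.
\end{lemma*}

\begin{proof}
By i), an isotropic line $\ell$ lies in at most one element of~$\Lambda$. Write $\ell$ as a limit of points $\gamma_j c_j$, with $\gamma_j$ in~$\Gamma$ and $c_j$ in a fixed compact subset of~$\HH^{p,q}$. The sequence $\gamma_j$ takes infinitely many values, so by ii) the line $\ell$ lies in an element of~$\Lambda$. Hence $\Lambda$ is a spread.

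The map $\xi$ is an equivariant homeomorphism onto~$\Lambda$, and a word hyperbolic group acts cocompactly on the distinct triples of its boundary (see \cite{Bo}).
\end{proof}

We call $\Lambda$ the limit set of~$\Gamma$.

\subsection{An invariant $p$-form}
\label{sec:2.5}

The following lemma is due to Tholozan~\cite{Th}. We include a proof. Let $G_0$ be the identity component of~$G$.

\begin{lemma*}
Let $\Gamma_0$ be a torsion-free discrete subgroup of~$G_0$ acting properly and cocompactly on~$\HH^{p,q}$. There is a closed $G_0$-invariant $p$-form $\Omega$ on~$X$ whose class in $H^p(\Gamma_0 \backslash X; \R)$ is nonzero.
\end{lemma*}

\begin{proof}
Let $E := \setsuch{(z,v) \in X \times \HH^{p,q}}{v \in z}$. The projection $E \to X$ is a bundle of $q$-spheres, with a $G_0$-invariant orientation. The projection $E \to \HH^{p,q}$ is a bundle whose fibers are copies of the symmetric space of $\OO(p,q)$, hence contractible. Let $\omega$ be the pullback to~$E$ of the volume form of~$\HH^{p,q}$, and let $\Omega$ be the integral of $\omega$ along the fibers of $E \to X$. It is a closed $G_0$-invariant $p$-form.

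Set $E' := \Gamma_0 \backslash E$ and $X' := \Gamma_0 \backslash X$. The projection from $E'$ to the closed oriented manifold $\Gamma_0 \backslash \HH^{p,q}$ is a homotopy equivalence. So the real cohomology of~$E'$ vanishes above degree $p+q$, and the class of~$\omega$ is nonzero. Consider the Gysin sequence
\[H^{j+q}(X') \longrightarrow H^{j+q}(E') \longrightarrow H^{j}(X') \longrightarrow H^{j+q+1}(X'),\]
where the middle arrow is integration along the fibers. If $j$ is the largest degree with $H^j(X') \neq 0$, this arrow is onto, hence $j \leq p$. Thus $H^{p+q}(X') = 0$, and the middle arrow is injective for $j = p$. It sends $[\omega]$ to~$[\Omega]$.
\end{proof}

\section{The barycentric vector field}
\label{sec:3}

In this chapter we construct the field~$V$, compute its derivative and prove Proposition~\ref{sec:1.3}.

\subsection{Definition}
\label{sec:3.1}

For a spread~$\Lambda$, set
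\[m(\Lambda) := \int_\Sigma \varphi_\Lambda \, d\sigma \in M = T_o X.\]
Since $K$ preserves $\sigma$ and acts linearly on~$S$, we have $m(g\Lambda) = g_* m(\Lambda)$ for $g$ in~$K$. Hence the formula
\[V_\Lambda(g o) := g_*\, m(g^{-1}\Lambda) \qquad (g \in G)\]
defines a vector field on~$X$, of norm at most~$\sqrt{k}$. It satisfies $V_{g\Lambda} = g_* V_\Lambda$ for all $g$ in~$G$. In particular it is invariant under the stabilizer of~$\Lambda$.

By~\eqref{eq:equiv} and a change of variables,
\begin{equation}
\label{eq:mean}
m(g^{-1}\Lambda) = \int_\Sigma \bigl( g^{-1} \cdot \varphi_\Lambda(v) \bigr)\, J_{g^{-1}}(v)\, d\sigma(v).
\end{equation}
The right-hand side can be differentiated in~$g$ without differentiating~$\varphi_\Lambda$. So $V_\Lambda$ is smooth, whatever the regularity of~$\Lambda$.

\subsection{Divergence along a $p$-plane}
\label{sec:3.2}

Let $T$ be a $p$-dimensional subspace of~$M$, let $Y_1, \ldots, Y_p$ be an orthonormal basis of~$T$, and let $\Pi$ be the orthogonal projection of $M$ onto~$T$. We define a map $\psi_T : \Sigma \to T$ by
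\[\psi_T(w,u) := k\, \Pi(w u^\tp).\]
For a measurable map $\varphi : \Sigma \to S$, we set
\begin{equation}
\label{eq:D}
D(\varphi, T) := -p + \int_\Sigma \sum_{l=1}^p \tr\bigl( (\varphi^\tp Y_l)^2 \bigr)\, d\sigma + \frac{n}{k} \int_\Sigma \scal{\varphi}{\psi_T}\, d\sigma.
\end{equation}

\begin{lemma*}
For every spread~$\Lambda$ and every $g$ in~$G$, we have $\dive_{g_* T} V_\Lambda = D(\varphi_{g^{-1}\Lambda}, T)$.
\end{lemma*}

\begin{proof}
By equivariance it is enough to treat the case $g = 1$. Write $\varphi = \varphi_\Lambda$ and let $Y$ be in~$M$. For $(w,u)$ in~$\Sigma$, we have
\[\exp(-t\widehat{Y})(w,u) = (w - tYu,\; u - tY^\tp w) + O(t^2).\]
Both components have norm $1 - t\scal{w}{Yu} + O(t^2)$. By~\eqref{eq:jac}, the Jacobian of $\exp(-t\widehat{Y})$ is $1 + tn\scal{w}{Yu} + O(t^2)$. Using \eqref{eq:inf} and~\eqref{eq:mean}, we get
\[\nabla_Y V_\Lambda = \frac{d}{dt}\Big|_{t=0} m\bigl(\exp(-t\widehat{Y})\Lambda\bigr) = -Y + \int_\Sigma \varphi Y^\tp \varphi \, d\sigma + n \int_\Sigma \scal{w}{Yu}\, \varphi \, d\sigma.\]
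It remains to sum the numbers $\scal{\nabla_{Y_l} V_\Lambda}{Y_l}$, noting that $\scal{\varphi Y^\tp \varphi}{Y} = \tr((\varphi^\tp Y)^2)$ and that $\sum_l \scal{w}{Y_l u} Y_l = \Pi(w u^\tp)$.
\end{proof}

\subsection{The flow is not uniformly contracting}
\label{sec:3.3}

\begin{proposition*}
Let $\Gamma$ be a discrete subgroup of~$G$ acting properly and cocompactly on~$\HH^{p,q}$, with limit set~$\Lambda$. The supremum of $D(\varphi_{g^{-1}\Lambda}, T)$, over all $g$ in~$G$ and all $p$-dimensional subspaces $T$ of~$M$, is nonnegative.
\end{proposition*}

\begin{proof}
The group $\Gamma$ is finitely generated, so by Selberg's lemma it has a torsion-free subgroup $\Gamma_0 \subset G_0$ of finite index. The field $V_\Lambda$ descends to a smooth bounded vector field on the complete manifold $\Gamma_0 \backslash X$. Its flow $\Phi_t$ is defined for all times.

Suppose that the supremum is $-c < 0$. Along the flow, the logarithmic derivative of the norm of a nonzero decomposable $p$-vector is the divergence of~$V_\Lambda$ along the $p$-plane that it spans. By Lemma~\ref{sec:3.2}, for $t \geq 0$, the map $\Phi_t$ therefore multiplies the $p$-volume of every smooth $p$-simplex by at most~$e^{-ct}$.

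The form $\Omega$ of Lemma~\ref{sec:2.5} is bounded, being invariant. So for every smooth singular $p$-cycle $C$ of $\Gamma_0 \backslash X$,
\[\int_C \Omega = \int_{(\Phi_t)_* C} \Omega = O(e^{-ct}) \quad\text{as } t \to \infty.\]
Thus all periods of~$\Omega$ vanish. By de Rham's theorem its class is zero, which contradicts Lemma~\ref{sec:2.5}.
\end{proof}

\section{Contraction of $p$-volumes}
\label{sec:4}

This chapter proves a quantitative form of Proposition~\ref{sec:1.4}. It uses only linear algebra.

\subsection{The inequality}
\label{sec:4.1}

\begin{theorem*}
Let $k \geq 2$ and $p \geq k(3k+5)$. Let $T$ be a $p$-dimensional subspace of~$M$, and let $\varphi : \Sigma \to S$ be a measurable map such that $\varphi(w,u)\, u = w$ for all $(w,u)$. Then
\[D(\varphi, T) \leq -\frac{1}{2k} \int_\Sigma |\varphi - \psi_T|^2 \, d\sigma.\]
\end{theorem*}

Note that $k(3k+5) = (q+1)(3q+8)$. The proof occupies \ref{sec:4.2} to~\ref{sec:4.4}. We write $\psi := \psi_T$, and all integrals are taken over~$\Sigma$ with respect to~$\sigma$.

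Here is the idea. We expand $D(\varphi, T)$ around $\varphi = \psi$. The constant and linear terms are governed by an operator~$Q$, which vanishes when $T$ is a Hurwitz space. The constraint $\varphi u = w$ bounds $Q$ in terms of $\varphi - \psi$. The quadratic term, whose coefficient is about $-p/2k$, then dominates.

\subsection{Partial transposition}
\label{sec:4.2}

Let $e_1, \ldots, e_k$ be the standard basis of~$\R^k$. An endomorphism $B$ of~$M$ is given by blocks $B_{ij} \in \End(\R^p)$, through the formula $B(Z) e_i = \sum_j B_{ij} Z e_j$. For a unit vector $u$ of~$\R^k$, we set $B_u := \sum_{i,j} u_i u_j B_{ij}$, so that
\begin{equation}
\label{eq:Bu}
B(w u^\tp)\, u = B_u w.
\end{equation}
Let $B^\tau$ be the endomorphism with blocks $(B^\tau)_{ij} := B_{ji}$. The map $B \mapsto B^\tau$ is an isometric involution of $\End(M)$. It preserves the trace, it preserves symmetric endomorphisms, and $(B^\tau)_u = B_u$.

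The blocks of $\Pi$ are $\Pi_{ij} = \sum_l (Y_l e_i)(Y_l e_j)^\tp$. Hence, for $Z$ in~$M$,
\begin{equation}
\label{eq:Pitau}
\Pi^\tau(Z) = \sum_{l=1}^p Y_l Z^\tp Y_l \quad\text{and}\quad \scal{\Pi^\tau Z}{Z} = \sum_{l=1}^p \tr\bigl( (Z^\tp Y_l)^2 \bigr).
\end{equation}
We define two symmetric endomorphisms $Q$ and $R$ of~$M$ by
\[Q := \frac{1}{2}(\Pi + \Pi^\tau) - \frac{1}{k} I \quad\text{and}\quad R(Z) := \Bigl( \sum_i Q_{ii} \Bigr) Z.\]
The blocks of~$Q$ satisfy $Q_{ij} = Q_{ji} = Q_{ij}^\tp$.

\begin{lemma*}
Let $B$ be an endomorphism of~$M$. We have:
\begin{enumerate}[label=\alph*)]
\item $\displaystyle \tr(Q\Pi) = |Q|^2$ and $\displaystyle \tr(RQ) = \frac{1}{k}|R|^2$;
\item $\displaystyle \int \scal{B\psi}{\psi} = \frac{k}{p} \tr(B\Pi)$;
\item $\displaystyle \int \scal{Q_u w}{B_u w} = \frac{2\tr(QB) + \tr(RB)}{pk(k+2)}$.
\end{enumerate}
\end{lemma*}

\begin{proof}~
\begin{enumerate}[label=\alph*)]
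\item We have $Q^\tau = Q$ and $\tr Q = p - p = 0$. Hence $\scal{Q}{\Pi} = \scal{Q}{\Pi^\tau}$, and their common value is $\scal{Q}{Q + \frac{1}{k}I} = |Q|^2$. Both sides of the second equality are equal to $|\sum_i Q_{ii}|^2$.
\item For $Y$, $Z$ in~$M$, we have $\int \scal{w u^\tp}{Y} \scal{w u^\tp}{Z} = \frac{1}{pk}\scal{Y}{Z}$. So the integral is $\frac{k^2}{pk} \tr(\Pi B \Pi)$.
\item Integration in~$w$ gives $\frac{1}{p}\tr(Q_u B_u)$. The mean of $u_i u_j u_{i'} u_{j'}$ on the unit sphere of~$\R^k$ is
\[\frac{\delta_{ij}\delta_{i'j'} + \delta_{ii'}\delta_{jj'} + \delta_{ij'}\delta_{ji'}}{k(k+2)}.\]
The first term of the numerator contributes $\sum_{i,j} \tr(Q_{ii} B_{jj}) = \tr(RB)$. Since $Q_{ij} = Q_{ji}$, each of the other two contributes $\sum_{i,j} \tr(Q_{ij} B_{ji}) = \tr(QB)$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Expansion of $D(\varphi, T)$}
\label{sec:4.3}

We set $\eta := \varphi - \psi$, and we define nonnegative numbers $\eps$, $a$, $r$, $c$ by
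\[\eps^2 := \int |\eta|^2, \qquad a^2 := \frac{k}{p}|Q|^2, \qquad r^2 := \frac{1}{p}|R|^2, \qquad c^2 := \frac{k}{p}|Q\Pi|^2.\]
By Lemma~\ref{sec:4.2}, we have
\begin{equation}
\label{eq:moments}
\int |\psi|^2 = k, \qquad \int \scal{Q\psi}{\psi} = a^2, \qquad \int |Q\psi|^2 = c^2.
\end{equation}

\begin{lemma*}
We have the identity
\[D(\varphi, T) = 2a^2 + 4\int \scal{Q\psi}{\eta} + \int \scal{\Pi^\tau \eta}{\eta} - \frac{p-k+2}{2k}\, \eps^2.\]
\end{lemma*}

\begin{proof}
Since $|\varphi|^2 = k$ and $\int |\psi|^2 = k$, we have $\int \scal{\varphi}{\psi} = k - \frac{1}{2}\eps^2$. Consider the symmetric endomorphism
\[A := \Pi^\tau + \Bigl(1 - \frac{2}{k}\Bigr) I = 2Q + (I - \Pi).\]
As $n - p = k-2$, formulas \eqref{eq:D} and~\eqref{eq:Pitau} give
\[D(\varphi, T) = k - 2 + \int \scal{\Pi^\tau \varphi}{\varphi} - \frac{n}{2k}\eps^2 = \int \scal{A\varphi}{\varphi} - \frac{n}{2k}\eps^2.\]
The map $\psi$ takes its values in~$T$, so $A\psi = 2Q\psi$. Writing $\varphi = \psi + \eta$, we obtain
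\[\int \scal{A\varphi}{\varphi} = 2a^2 + 4\int \scal{Q\psi}{\eta} + \int \scal{\Pi^\tau \eta}{\eta} + \Bigl(1 - \frac{2}{k}\Bigr)\eps^2.\]
Finally $\frac{n}{2k} - 1 + \frac{2}{k} = \frac{p-k+2}{2k}$.
\end{proof}

\subsection{End of the proof}
\label{sec:4.4}

We now use the constraint $\varphi u = w$. By~\eqref{eq:Bu}, we have $\psi u = k\Pi_u w = w + h$, where
\[h := k\, Q_u w.\]
Therefore $\eta u = -h$, and we have an orthogonal decomposition
\[\eta = -h u^\tp + \eta' \quad\text{with}\quad \eta' u = 0.\]
Define $x, y \geq 0$ by $x^2 := \int |h|^2$ and $y^2 := \int |\eta'|^2$, so that $\eps^2 = x^2 + y^2$.

~

\underline{The constant and linear terms.} Lemma~\ref{sec:4.2}~c) with $B = Q$ gives
\begin{equation}
\label{eq:x}
(k+2)\, x^2 = 2a^2 + r^2.
\end{equation}
By~\eqref{eq:Bu}, we have $\scal{Q\psi}{h u^\tp} = k^2 \scal{(Q\Pi)_u w}{Q_u w}$. The same lemma with $B = Q\Pi$, and the bound $|\tr(RQ\Pi)| \leq |R|\,|Q\Pi|$, give
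\begin{equation}
\label{eq:cross}
\int \scal{Q\psi}{h u^\tp} = \frac{k}{p(k+2)} \bigl( 2|Q\Pi|^2 + \tr(RQ\Pi) \bigr) \geq \frac{2c^2 - \sqrt{k}\, rc}{k+2}.
\end{equation}
Moreover $\int \scal{Q\psi}{\eta'} \leq cy$ by~\eqref{eq:moments}. We combine this with \eqref{eq:x} and~\eqref{eq:cross}, then maximize in~$r$, then in~$c$:
\begin{align}
2a^2 + 4\int \scal{Q\psi}{\eta}
&\leq (k+2)x^2 - r^2 + \frac{4\sqrt{k}\, rc - 8c^2}{k+2} + 4cy \notag \\
&\leq (k+2)x^2 - \frac{4(k+4)}{(k+2)^2}\, c^2 + 4cy \notag \\
&\leq (k+2)x^2 + \frac{(k+2)^2}{k+4}\, y^2 \notag \\
&\leq (k+2)x^2 + (k+1)y^2. \label{eq:linear}
\end{align}

~

\underline{The quadratic term.} Let $\|Z\|_1$ denote the sum of the singular values of an element $Z$ of~$M$. This is a norm. Since $\eta'$ has rank at most $k-1$, we have $\|\eta\|_1 \leq |h| + \sqrt{k-1}\, |\eta'|$. By the lemma below,
\[\scal{\Pi^\tau \eta}{\eta} \leq |h|^2 + \frac{k}{2}|\eta'|^2 + \sqrt{k-1}\, |h|\, |\eta'|.\]
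The last term is at most $\frac{k-1}{4}|h|^2 + |\eta'|^2$. Hence
\begin{equation}
\label{eq:quadratic}
\int \scal{\Pi^\tau \eta}{\eta} \leq \frac{k+3}{4}\, x^2 + \Bigl(\frac{k}{2} + 1\Bigr) y^2.
\end{equation}

~

\underline{Conclusion.} The assumption $p \geq k(3k+5)$ means that
\[\frac{p-k+2}{2k} \geq \frac{3k}{2} + 2 + \frac{1}{k}.\]
Inserting \eqref{eq:linear} and~\eqref{eq:quadratic} in Lemma~\ref{sec:4.3}, we find
\[D(\varphi, T) \leq -\Bigl( \frac{k-3}{4} + \frac{1}{k} \Bigr) x^2 - \frac{1}{k}\, y^2.\]
We have $\frac{k-3}{4} + \frac{1}{k} \geq \frac{1}{2k}$ for all $k \geq 2$. So $D(\varphi, T) \leq -\frac{1}{2k}\eps^2$, which proves Theorem~\ref{sec:4.1}. \qed

~

It remains to justify the bound used for the quadratic term.

\begin{lemma*}
For every $Z$ in~$M$, we have $\scal{\Pi^\tau Z}{Z} \leq \frac{1}{2}\bigl( |Z|^2 + \|Z\|_1^2 \bigr)$.
\end{lemma*}

\begin{proof}
By~\eqref{eq:Pitau}, the left-hand side is the trace on~$T$ of the quadratic form $Y \mapsto \tr((Z^\tp Y)^2)$. It is therefore at most the sum of the positive eigenvalues of this form on~$M$. Choose orthonormal bases of $\R^k$ and~$\R^p$ in which $Z$ is diagonal, with entries $s_1, \ldots, s_k \geq 0$. The form becomes $\sum_{i,j \leq k} s_i s_j Y_{ij} Y_{ji}$. Its eigenvalues are the~$s_i^2$, the $\pm s_i s_j$ for $i < j$, and~$0$. The positive ones add up to $\sum_i s_i^2 + \sum_{i<j} s_i s_j$, which is the right-hand side.
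\end{proof}

\section{Linearity of the limit set}
\label{sec:5}

We now put the two previous chapters together to obtain Proposition~\ref{sec:1.5}.

\subsection{Triples of isotropic subspaces}
\label{sec:5.1}

We call a triple of elements of~$S$ \emph{independent} if the three subspaces span a space of dimension~$3k$. This is an open condition, and it implies that they are pairwise transverse.

\begin{lemma*}
Let $(g_j)$ be a sequence in~$G$ and $(\theta_j)$ a sequence in $S \times S \times S$. Suppose that $\theta_j$ converges to a pairwise transverse triple and that $g_j \theta_j$ converges to an independent triple. Then the sequence $(g_j)$ is bounded in~$G$.
\end{lemma*}

\begin{proof}
By Witt's theorem, $G$ acts transitively on transverse pairs. After multiplying $g_j$ on both sides by convergent sequences, we may therefore assume that $\theta_j$ and $g_j \theta_j$ both begin with a fixed transverse pair $(U, U')$. Write $\R^{p,k} = U \oplus W \oplus U'$, where $W := (U \oplus U')^\perp$ is positive definite, and choose dual bases of $U$ and~$U'$. Then $g_j$ is block diagonal:
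\[g_j = \bigl(f_j,\; \kappa_j,\; (f_j^\tp)^{-1}\bigr) \quad\text{with } f_j \in \GL(k, \R) \text{ and } \kappa_j \in \OO(W).\]

A maximal isotropic subspace transverse to~$U'$ is the graph of a linear map $(A, B) : U \to W \oplus U'$. It is transverse to~$U$ if and only if $B$ is invertible. It forms an independent triple with $U$ and~$U'$ if and only if $A$ is injective. Let $(A_j, B_j)$ and $(A'_j, B'_j)$ correspond to the third entries of $\theta_j$ and of~$g_j \theta_j$. These sequences converge, and
\[A'_j f_j = \kappa_j A_j, \qquad f_j^\tp B'_j f_j = B_j.\]
The limit of $A'_j$ is injective, so the first equality shows that $|f_j|$ is bounded. The limit of $B_j$ is invertible, so the second shows that $\det f_j$ stays away from~$0$. Hence $(f_j)$ is bounded in $\GL(k, \R)$.
\end{proof}

\subsection{Passing to the limit}
\label{sec:5.2}

\begin{theorem*}
Let $p \geq k(3k+5)$. Let $\Gamma$ be a discrete subgroup of~$G$ acting properly and cocompactly on~$\HH^{p,q}$, with limit set~$\Lambda$. Then there exist $g$ in~$G$ and a Hurwitz space~$T$ such that $g^{-1}\Lambda = \Lambda_T$.
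\end{theorem*}

\begin{proof}
By Proposition~\ref{sec:3.3} and Theorem~\ref{sec:4.1}, there are elements $g_j$ of~$G$ and $p$-dimensional subspaces $T_j$ of~$M$ such that the maps $\varphi_j := \varphi_{g_j^{-1}\Lambda}$ satisfy
\[\int_\Sigma |\varphi_j - \psi_{T_j}|^2 \, d\sigma \longrightarrow 0.\]
After extraction, $T_j$ converges to a subspace~$T$ and $\varphi_j$ converges almost everywhere to~$\psi_T$. Since $\psi_T$ is continuous, we get, for every $(w,u)$ in~$\Sigma$,
\[\psi_T(w,u) \in S \quad\text{and}\quad \psi_T(w,u)\, u = w.\]
For fixed~$u$, the linear map $w \mapsto k\Pi(w u^\tp)$ from $\R^p$ to~$T$ thus sends the unit sphere into~$S$. It is injective, hence bijective. So $T$ is a Hurwitz space, and $\psi_T = \varphi_{\Lambda_T}$.

The spread $\Lambda_T$ contains an independent triple. Indeed, take $\varphi$ in~$\Lambda_T$. Since $p > k^2$, the linear map $Z \mapsto \varphi^\tp Z$ is not injective on~$T$, so there is $\varphi'$ in~$\Lambda_T$ with $\varphi^\tp \varphi' = 0$. The graphs of $\varphi$, $-\varphi$ and~$\varphi'$ span $\im\varphi \oplus \im\varphi' \oplus \R^k$.

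The triples of points of~$\Sigma$ whose image under~$\psi_T$ is independent therefore form a nonempty open set. We choose such a triple $(v_1, v_2, v_3)$ at whose points $\varphi_j$ converges to~$\psi_T$. The triples
\[\theta_j := \bigl(\varphi_j(v_1), \varphi_j(v_2), \varphi_j(v_3)\bigr)\]
then converge to an independent triple, and $g_j \theta_j$ is in~$\Lambda^{(3)}$ for large~$j$.

Multiplying $g_j$ on the left by an element of~$\Gamma$ changes neither $\varphi_j$ nor~$\theta_j$. By Lemma~\ref{sec:2.4}, we may thus assume, after extraction, that $g_j \theta_j$ converges in~$\Lambda^{(3)}$. Lemma~\ref{sec:5.1}, applied to $g_j^{-1}$ and to the triples $g_j \theta_j$, shows that $(g_j)$ is bounded. Let $g$ be the limit of a subsequence. By~\eqref{eq:equiv}, along this subsequence $\varphi_j$ converges everywhere to~$\varphi_{g^{-1}\Lambda}$. The continuous maps $\varphi_{g^{-1}\Lambda}$ and $\varphi_{\Lambda_T}$ agree almost everywhere, so they are equal, and so are their images.
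\end{proof}

\section{Symmetries of Hurwitz spreads}
\label{sec:6}

This last chapter contains the proof of Proposition~\ref{sec:1.6}, followed by that of Theorem~\ref{sec:1.1} and of its corollaries. In \ref{sec:6.1} and~\ref{sec:6.2} we assume that $k \geq 2$ and $p > k^2$, that $T$ is a Hurwitz space, and that the stabilizer $L$ of $\Lambda_T$ in~$G$ is not compact.

\subsection{A division algebra}
\label{sec:6.1}

\begin{proposition*}
There is a $k$-dimensional division subalgebra $\cA$ of $\End(\R^k)$ such that $T\cA \subset T$ and such that $a^\tp a$ is scalar for all $a$ in~$\cA$. In particular $k = 2$ or $k = 4$.
\end{proposition*}

\begin{proof}
The group $L$ is closed and semialgebraic, so it has finitely many components. Its Lie algebra therefore contains an element $\zeta$ as in~\eqref{eq:lie} with $Y \neq 0$. For $\varphi$ in~$\Lambda_T$, the derivative~\eqref{eq:inf} lies in~$T$. Adding its values at $\varphi$ and at~$-\varphi$, we get
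\begin{equation}
\label{eq:tangent}
Y - \varphi Y^\tp \varphi \in T \quad\text{for all } \varphi \in \Lambda_T.
\end{equation}

We first show that $Y$ is in~$T$. We use the notation of \ref{sec:3.2} and~\ref{sec:4.2}. For a unit vector~$u$, the vectors $\sqrt{k}\, Y_l u$ form an orthonormal basis of~$\R^p$, so $\Pi_u = \frac{1}{k}I$ and $Q_u = 0$. As $Q_{ij} = Q_{ji}$, this gives $Q = 0$, that is, $k\Pi^\tau = 2I - k\Pi$. Summing \eqref{eq:tangent} over the $p$ elements $\varphi = \sqrt{k}\, Y_l$ and using~\eqref{eq:Pitau}, we see that $T$ contains
\[pY - k\Pi^\tau Y = (p-2)Y + k\Pi Y.\]
Since $p > 2$, the matrix $Y$ is in~$T$.

After rescaling, $Y$ is an element $\varphi_0$ of~$\Lambda_T$. By~\eqref{eq:tangent}, $Z \varphi_0^\tp Z$ is in~$T$ for all $Z$ in~$T$. By polarization,
\begin{equation}
\label{eq:polar}
Z \varphi_0^\tp Z' + Z' \varphi_0^\tp Z \in T \quad\text{for all } Z, Z' \in T.
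\end{equation}
We set
\[T' := \setsuch{Z \in T}{\varphi_0^\tp Z = 0} \quad\text{and}\quad \cA := \setsuch{a \in \End(\R^k)}{T' a \subset T'}.\]
Then $\cA$ is a unital subalgebra of $\End(\R^k)$. Since $p > k^2$, the space $T'$ contains an element $\varphi_1$ of~$S$. For $a$ in~$\cA$, the matrix $a^\tp a = (\varphi_1 a)^\tp (\varphi_1 a)$ is scalar. So every nonzero element of~$\cA$ is invertible, and $\cA$ is a division algebra. Fix a unit vector~$u$. The map $a \mapsto au$ is injective on~$\cA$, hence $\dim \cA \leq k$.

For $Z$ in~$T$ and $Z'$ in~$T'$, formula~\eqref{eq:polar} says that $Z' \varphi_0^\tp Z$ is in~$T$. This matrix is killed by~$\varphi_0^\tp$, so it is in~$T'$. Thus
\[\varphi_0^\tp T \subset \cA.\]

Now consider the $k$-dimensional space $T'' := \setsuch{Z \in T}{Zu \in \im \varphi_0}$. Let $Z$ be in~$T''$ and $a := \varphi_0^\tp Z$. Both $Z$ and~$a$ are multiples of isometries, and $|au| = |Zu|$. Hence $|\varphi_0^\tp Z v| = |Zv|$ for all $v$ in~$\R^k$. This means that $\im Z \subset \im \varphi_0$, so that $Z = \varphi_0 a$. We have shown that $T'' \subset \varphi_0 \cA$. Comparing dimensions, we get $\dim \cA = k$ and $\varphi_0 \cA = T'' \subset T$.

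For any $Z$ in~$T$, the matrix $Z - \varphi_0 (\varphi_0^\tp Z)$ is then in~$T'$. So $T = T' \oplus \varphi_0 \cA$, and $T\cA \subset T$. By the theorem of Frobenius, $\cA$ is isomorphic to $\mathbb{C}$ or to the quaternions.
\end{proof}

\subsection{The stabilizer}
\label{sec:6.2}

\begin{theorem*}
Under the above assumptions, $d := p/k$ is an integer. Either $k = 2$ and $L$ is conjugate in~$G$ to $\Unit(d,1) \rtimes \Z/2\Z$, or $k = 4$ and $L$ is conjugate in~$G$ to $\Sp(d,1) \cdot \Sp(1)$.
\end{theorem*}

\begin{proof}
We keep $\cA$, $u$, $\varphi_0$ and~$\varphi_1$ from the previous proof. Let $\F$ be the commutant of $\cA$ in $\End(\R^k)$. Since $\R^k = \cA u$, the algebra $\F$ consists of the maps $au \mapsto aa'u$ with $a'$ in~$\cA$. It is a copy of $\mathbb{C}$ or of the quaternions, whose elements of modulus~$1$ are isometries of~$\R^k$.

Every vector of~$\R^p$ is of the form $Zu$ for a unique $Z$ in~$T$. For $f$ in~$\F$, we set $f \cdot (Zu) := Zfu$. If $v = au$ with $a$ in~$\cA$, then $Za$ is in~$T$, and so
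\begin{equation}
\label{eq:Flinear}
f \cdot (Zv) = Zafu = Zfv.
\end{equation}
It follows that we have made $\R^p$ into an $\F$-vector space, that scalars of modulus~$1$ act on it isometrically, and that the elements of~$T$ are $\F$-linear. Hence $\R^{p,k}$ is an $\F$-vector space, $b$ is the real part of a Hermitian form of signature $(d,1)$, and the elements of~$\Lambda_T$ are isotropic $\F$-lines. As $\Lambda_T$ is a spread, it is the set of all isotropic $\F$-lines. In particular, $L$ contains the normalizer of $\F$ in~$G$.

For the reverse inclusion, it suffices to show that a real endomorphism $f$ of~$\R^{p,k}$ which preserves every element of~$\Lambda_T$ belongs to~$\F$. Write $f$ in blocks $f_{ij}$ with respect to $\R^p \oplus \R^k$. The assumption reads
\[f_{11}\varphi + f_{12} = \varphi f_{21} \varphi + \varphi f_{22} \quad\text{for all } \varphi \in \Lambda_T.\]
Comparing $\varphi$ and~$-\varphi$, we get $f_{12} = \varphi f_{21} \varphi$ and $f_{11}\varphi = \varphi f_{22}$. The image of $f_{12}$ lies in $\im\varphi_0 \cap \im\varphi_1 = 0$. So $f_{12} = 0$; then $f_{21}\varphi = 0$ for all $\varphi$ in~$\Lambda_T$, and $f_{21} = 0$. Next, $f_{11} Z = Z f_{22}$ for all $Z$ in~$T$. Taking $Z = \varphi_0$ and $Z = \varphi_0 a$ shows that $f_{22}$ commutes with~$\cA$. Thus $f_{22}$ is in~$\F$ and, by~\eqref{eq:Flinear}, $f_{11}$ is its action on~$\R^p$.

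Hence $L$ is the normalizer of $\F$ in~$G$. The centralizer of~$\F$ is $\Unit(d,1)$ or $\Sp(d,1)$. The only nontrivial automorphism of the real algebra~$\mathbb{C}$ is conjugation, and all automorphisms of the quaternions are inner. This gives the two groups of the statement.
\end{proof}

\subsection{Proof of the main theorem and of its corollaries}
\label{sec:6.3}

\begin{proof}[Proof of Theorem~\ref{sec:1.1}]
By Theorem~\ref{sec:5.2}, a conjugate of~$\Gamma$ lies in the stabilizer $L$ of a Hurwitz spread. Since $\HH^{p,q}$ is not compact, the discrete group $\Gamma$ is infinite, so $L$ is not compact. By Theorem~\ref{sec:6.2}, $L$ is conjugate to one of the two groups of the statement. These act transitively on~$\HH^{p,q}$ with compact stabilizers. A discrete subgroup of~$L$ which acts cocompactly on~$\HH^{p,q}$ is therefore a cocompact lattice of~$L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
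Suppose that $\HH^{p,q}$ has a compact quotient and that $(p,q)$ is not in the list~\eqref{eq:list}. By (\cite{K-M-T}~Th.~1.7), $p$ is a multiple of~$2^{\nu(q)}$. That theorem is stated for $\HH^{p,q}/\{\pm 1\}$, on which the same groups act properly and cocompactly. As $2^{\nu(1)} = 2$ and $2^{\nu(3)} = 4$, we have $q \neq 1, 3$. Theorem~\ref{sec:1.1} now gives
\[2^{\nu(q)} \leq p < (q+1)(3q+8).\]
For $20 \leq q \leq 23$, the left-hand side is $2048$ and the right-hand side is at most~$1848$. For $q \geq 24$ we have $2^{\lfloor q/2 \rfloor} > (q+1)(3q+8)$, by induction from $q$ to~$q+2$. So $q \leq 19$, and $p$ is a multiple of~$2^{\nu(q)}$ not exceeding the bound in the following table.

\begin{center}
\begin{tabular}{c|ccccccccc}
$q$ & 2 & 4 & 5 & 6 & 7 & 8 & 9 & 10 & 11 \\ \hline
$2^{\nu(q)}$ & 4 & 8 & 8 & 8 & 8 & 16 & 32 & 64 & 64 \\
largest $p$ & 40 & 96 & 136 & 176 & 224 & 272 & 320 & 384 & 448
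\end{tabular}

\medskip

\begin{tabular}{c|cccccccc}
$q$ & 12 & 13 & 14 & 15 & 16 & 17 & 18 & 19 \\ \hline
$2^{\nu(q)}$ & 128 & 128 & 128 & 128 & 256 & 512 & 1024 & 1024 \\
largest $p$ & 512 & 640 & 640 & 768 & 768 & 1024 & 1024 & 1024
\end{tabular}
\end{center}

The table describes $156$ pairs. One of them is $(8,7)$, which belongs to~\eqref{eq:list}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
For $q \geq 2$, the space $\HH^{p,q}$ is simply connected, with isometry group~$G$. Hence $N$ is the quotient of~$\HH^{p,q}$ by a discrete subgroup $\Gamma$ of~$G$ acting properly, freely and cocompactly. By Theorem~\ref{sec:1.1}, $q = 3$ and we may take $\Gamma$ to be a cocompact lattice of $\Sp(d,1) \cdot \Sp(1)$. The map sending a vector to the quaternionic line that it spans is an equivariant bundle of $3$-spheres from $\HH^{4d,3}$ onto quaternionic hyperbolic space. We divide it by a torsion-free subgroup of finite index of~$\Gamma$.
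\end{proof}

\end{document}
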